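\documentclass[twoside,10pt,a4paper]{amsart}
\usepackage{amsthm,amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Kernel Unipotent Conjecture]{The Kernel Unipotent Conjecture fails for global fields\\ and holds for local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime, let $F$ be a field containing a primitive $p$-th root of unity, and let $G$ be the Galois group of the maximal $p$-extension of $F$. The Kernel Unipotent Conjecture of J.~Min\'a\v{c} and N.~D.~T\^an predicts that the $n$-th term of the Zassenhaus filtration of $G$ is the intersection of the kernels of all unitriangular representations $G\to U_n(\Fp)$.

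We disprove this for every $p$. The conjecture fails for $F=\mathbb{C}(X,Y,Z)$, and for a Galois group with six generators, whenever $n\geq\min(p+5,9)$. It fails for every infinite finitely generated field whenever $n\geq p^3+p^2+p+4$; for instance, it fails for $F=\mathbb{Q}$, $p=2$ and $n\geq 18$. In contrast, we prove it for all $n$ when $F$ is a non-archimedean local field.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the following conjecture of J.~Min\'a\v{c} and N.~D.~T\^an.

\begin{conjecture}[Kernel Unipotent Conjecture, \cite{MT17,MT15}]\label{conj}
Let $F$ be a field containing a primitive $p$-th root of unity, and let $G$ be the Galois group of its maximal $p$-extension. Then for every $n\geq 3$, the $n$-th term of the Zassenhaus filtration of $G$ is
\[ G_{(n)}=\bigcap_{\rho:G\to U_n(\Fp)}\ker\rho . \]
\end{conjecture}

It was proposed together with the Massey Vanishing Conjecture, as a restriction on the groups that can occur as absolute Galois groups. The case $n=3$ is known by work of Min\'a\v{c} and Spira \cite{MS96} and of Efrat and Min\'a\v{c} \cite{EM17}. For arbitrary $n$, the equality was proved for free pro-$p$ groups by Efrat \cite{Ef14}, and for odd rigid fields and Demushkin groups of rank $2$ by Min\'a\v{c} and T\^an \cite{MT15}. The appendix to \cite{MT15} gives abstract pro-$p$ groups for which it fails. We know of no earlier counterexample among Galois groups.

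We show that the conjecture is false for every $p$. The rest of this section sets up a criterion for it in terms of a graded algebra. The second section gives a first counterexample, a group with six generators (Theorem~\ref{sixthm}). The third treats rational function fields such as $\mathbb{C}(X,Y,Z)$, where the conjecture fails for all $n\geq\min(p+5,9)$ (Theorem~\ref{ratthm}). In the last section we show that it fails for all global fields and holds for all non-archimedean local fields (Theorem~\ref{mainthm}). The range $4\leq n<\min(p+5,9)$ stays open. Our results do not decide the Massey Vanishing Conjecture, which is true for number fields \cite{HW23}.

The method has parallels with two observations in M.~Langer's study of secondary products in Tate cohomology \cite{La08}, and is partly motivated by the second. First, whole families of products can be shown to vanish by placing their ingredients in a two-sided ideal that the relevant functionals cannot see \cite[\S 3.2]{La08}. Second, for the quaternion group over $\mathbb{F}_2$, the equation $ab=0$ has so few solutions that the ordinary triple Massey products miss a class which a matric one detects \cite[\S 2.5]{La08}. We find the same gap in Galois groups. Commuting elements leave so few representations in $U_n$ that these all miss a certain ideal, and block triangular representations show that this ideal contains non-zero leading terms of group elements.

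\subsection{Notations and conventions}
We fix a prime $p$. The letter $k$ denotes a discrete field of characteristic $p$, and $U_n(k)$ is the group of upper triangular $n\times n$-matrices with ones on the diagonal. The $d$-th diagonal of a matrix consists of the entries $(i,i+d)$. Homomorphisms of profinite groups are continuous. For a pro-$p$ group $G$ we put
\[ G_{\langle n\rangle,k}=\bigcap_{\rho:G\to U_n(k)}\ker\rho,\qquad G_{\langle n\rangle}=G_{\langle n\rangle,\Fp}. \]
We write $G_F(p)$ for the maximal pro-$p$ quotient of the absolute Galois group of a field $F$. Tensor products are taken over $\Fp$. In an algebra, $\ad_a(b)=[a,b]=ab-ba$.

\subsection{The graded group algebra}
Let $G$ be a pro-$p$ group. For a finite quotient $A$ of $G$, let $I_A\subset\Fp[A]$ be the augmentation ideal, and put $I^d=\varprojlim I_A^d\subset\Fp[[G]]$. By Jennings' theorem (see \cite[Ch.~11, 12]{DDMS}), the Zassenhaus filtration is
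\[ G_{(d)}=\{g\in G\mid g-1\in I^d\}. \]
We will work in the graded algebra
\[ \Lambda=\Lambda(G)=\bigoplus_{d\geq0}\Lambda_d,\qquad \Lambda_d=I^d/I^{d+1}, \]
which is functorial in $G$. We abbreviate $\Lambda(G_F(p))$ to $\Lambda(F)$. Every finite-dimensional subspace of $\Lambda(G)$ injects into $\Lambda(A)$ for some finite quotient $A$.

For $g\in G_{(d)}$, let $\bar g\in\Lambda_d$ be the class of $g-1$. The map $g\mapsto\bar g$ is a homomorphism with kernel $G_{(d+1)}$, and it is onto if $d=1$. If $g\in G_{(d)}$ and $h\in G_{(e)}$, then $ghg^{-1}h^{-1}$ lies in $G_{(d+e)}$ and has class $[\bar g,\bar h]$. A \emph{Lie element} is a homogeneous element of the Lie subalgebra generated by $\Lambda_1$. By what was just said, every Lie element of degree $d$ has the form $\bar g$ with $g\in G_{(d)}$.

We also have $g^{p^j}\in G_{(p^j)}$, because $g^{p^j}-1=(g-1)^{p^j}$. Hence for $\sigma,\tau\in G$,
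\begin{equation}\label{tame}
\sigma\tau\sigma^{-1}=\tau^{\theta}\ \text{ with }\ \theta\in1+p^2\Z_p\quad\Longrightarrow\quad[\bar\sigma,\bar\tau]=0\ \text{ in }\Lambda_2 .
\end{equation}

\subsection{The ideal $J$}
A representation $\rho:G\to U_n(k)$ extends to $\Fp[[G]]$, and it maps $I^d$ to matrices which vanish below the $d$-th diagonal. In particular $G_{(n)}\subseteq G_{\langle n\rangle,k}$. Keeping only the $d$-th diagonal in degree $d$, we obtain a ring homomorphism $\bar\rho$ from $\Lambda$ to the $n\times n$-matrices over $k$.

Let $\chi_i(x)$ be the entry $(i,i+1)$ of $\bar\rho(x)$, for $x\in\Lambda_1$. We call $\chi_1,\dots,\chi_{n-1}$ the \emph{characters} of $\rho$. For $x_1,\dots,x_d\in\Lambda_1$, the entry $(i,i+d)$ of $\bar\rho(x_1\cdots x_d)$ is
\begin{equation}\label{entry}
\chi_i(x_1)\,\chi_{i+1}(x_2)\cdots\chi_{i+d-1}(x_d).
\end{equation}

\begin{definition}
Let $J_k=J_k(G)$ be the intersection of the kernels of $\bar\rho$, for all $n$ and all $\rho:G\to U_n(k)$. We write $J$ for $J_{\Fp}$.
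\end{definition}

This is a homogeneous two-sided ideal of $\Lambda$. It is an analogue of the common annihilator of the truncated point modules of \cite{ATV}.

\begin{proposition}\label{criterion}
Let $G$ be a pro-$p$ group.
\begin{itemize}
\item[(i)] If $J_k$ contains a non-zero Lie element of degree $n-1$, then $G_{\langle n\rangle,k}\neq G_{(n)}$.
\item[(ii)] If $J=0$, then $G_{\langle n\rangle}=G_{(n)}$ for all $n$.
\end{itemize}
\end{proposition}
\begin{proof}
Ad (i): Write the element as $\bar g$ with $g\in G_{(n-1)}$. Since $\bar g\neq0$, we have $g\notin G_{(n)}$. For $\rho:G\to U_n(k)$, the matrix $\rho(g)-1$ is concentrated in the upper right corner, so it equals $\bar\rho(\bar g)=0$.

Ad (ii): Let $g\in G_{(d)}\setminus G_{(d+1)}$ with $d<n$. As $\bar g\notin J$, some entry $(i,i+d)$ of some $\rho(g)$ is non-zero. The rows and columns $i,\dots,i+d$ of $\rho$ form a representation in $U_{d+1}(\Fp)\subseteq U_n(\Fp)$ which does not kill $g$.
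\end{proof}

By Dwyer's theorem \cite{Dw75}, representations in $U_n(\Fp)$ correspond to defining systems for which an ordinary Massey product of the $\chi_i$ vanishes. Block triangular representations play the same role for the matric Massey products of \cite{May}. We will use the language of representations throughout.

\subsection{Free pro-$p$ groups}
As an illustration, we recover the theorem of Efrat \cite{Ef14} in finite rank.

\begin{theorem}
If $G$ is a finitely generated free pro-$p$ group, then $G_{\langle n\rangle}=G_{(n)}$ for all $n$.
\end{theorem}
\begin{proof}
Since $G$ is finitely generated, $\Lambda_1^{\otimes d}\to\Lambda_d$ is onto. Since $G$ is free, any $d$ linear forms on $\Lambda_1$ are the characters of some representation in $U_{d+1}(\Fp)$. By \eqref{entry}, a preimage of an element of $J\cap\Lambda_d$ is killed by every $\chi_1\otimes\dots\otimes\chi_d$, so it is zero. Now apply Proposition~\ref{criterion}.(ii).
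\end{proof}

\section{A group with six generators}\label{secsix}

Write $\amalg$ for the free pro-$p$ product, and consider
\[ G_6=\Bigl(\Z_p\times\bigl((\Z_p\times(\Z_p\amalg\Z_p))\amalg\Z_p\bigr)\Bigr)\amalg\Z_p . \]
Call the generators, from left to right, $t,s,x_1,x_2,y,z$. The defining relations say that $s$ commutes with $x_1,x_2$, and that $t$ commutes with $s,x_1,x_2,y$.

Every group built from $\Z_p$ by finitely many free pro-$p$ products and direct products with $\Z_p$ has the form $G_F(p)$, for some field $F$ containing a primitive $p$-th root of unity; see \cite{SZ22}. So the next theorem already disproves Conjecture~\ref{conj}.

\begin{theorem}\label{sixthm}
Let $G=G_6$.
\begin{itemize}
\item[(a)] If $n\geq9$, then $G_{\langle n\rangle,k}\neq G_{(n)}$ for every field $k$ of characteristic $p$.
\item[(b)] If $n\geq p+5$, then $G_{\langle n\rangle}\neq G_{(n)}$.
\end{itemize}
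\end{theorem}

In \S\ref{commuting} and \S\ref{liepoly}, the group $G$ is an arbitrary pro-$p$ group.

\subsection{Commuting elements}\label{commuting}
Put $f(S,T)=S^pT-ST^p$. Up to a sign, this is the product of $p+1$ pairwise non-proportional linear forms over $\Fp$.

\begin{proposition}\label{invisible}
Let $s,t,x,y\in\Lambda_1$.
\begin{itemize}
\item[(i)] If $t$ commutes with $x$ and $y$, then $t[x,y]\in J_k$ for every $k$.
\item[(ii)] If $s$ and $t$ commute, then $f(s,t)\in J$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\rho$ have characters $\chi_i$. If $a,b\in\Lambda_1$ commute, then \eqref{entry} gives
\begin{equation}\label{prop}
\chi_i(a)\chi_{i+1}(b)=\chi_i(b)\chi_{i+1}(a)\qquad\text{for all }i.
\end{equation}

Ad (i): Put $v_i=(\chi_i(x),\chi_i(y))\in k^2$. As $t[x,y]=xty-ytx$, the entry $(i,i+3)$ of $\bar\rho(t[x,y])$ is $\chi_{i+1}(t)\det(v_i,v_{i+2})$. By \eqref{prop},
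\[ \chi_{i+1}(t)\,v_i=\chi_i(t)\,v_{i+1},\qquad\chi_{i+1}(t)\,v_{i+2}=\chi_{i+2}(t)\,v_{i+1}. \]
So either $\chi_{i+1}(t)=0$, or both $v_i$ and $v_{i+2}$ are multiples of $v_{i+1}$. In both cases the entry vanishes.

Ad (ii): Now $k=\Fp$. Put $v_j=(\chi_j(s),\chi_j(t))$, and consider the entry $(i,i+p+1)$ of $\bar\rho(f(s,t))$. If one of $v_i,\dots,v_{i+p}$ is zero, then so is the entry. Otherwise \eqref{prop} shows that $v_j=c_j(\alpha,\beta)$ for $i\leq j\leq i+p$, with $c_j,\alpha,\beta\in\Fp$. The entry is then $c_i\cdots c_{i+p}(\alpha^p\beta-\alpha\beta^p)=0$.
\end{proof}

\subsection{Two Lie polynomials}\label{liepoly}
The elements just found are not Lie elements, so Proposition~\ref{criterion} does not apply to them. We will let them act on a further element $z$.

Call $s,t,x_1,x_2,y\in\Lambda_1$ \emph{admissible} if $s$ commutes with $x_1,x_2$ and $t$ commutes with $s,x_1,x_2,y$. In that case put $w=[x_1,x_2]$ and $w'=[s,y]$. For $z\in\Lambda_1$ define
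\[ \lambda(z)=\ad_t\ad_w\ad_{w'}\ad_w(z),\qquad\mu(z)=f(\ad_s,\ad_t)\ad_w(z). \]
These are Lie elements of degrees $8$ and $p+4$, respectively.

\begin{proposition}\label{liein}
We have $\lambda(z)\in J_k$ for every $k$, and $\mu(z)\in J$.
\end{proposition}
\begin{proof}
By Proposition~\ref{invisible}.(i), the elements $sw=ws$, $tw=wt$ and $tw'=w't$ lie in $J_k$. Therefore
\[ ww'w=(ws)yw-wy(sw)\in J_k . \]
Expand $\lambda(z)$ into sixteen terms, in each of which the factors $t,w,w',w$ are distributed over the two sides of $z$. If $t$ shares its side with another factor, the term lies in $J_k$. The two remaining terms are $\pm tz\,ww'w$ and $\pm ww'w\,zt$, and they lie in $J_k$ as well.

Let $L_a$ and $R_a$ denote left and right multiplication by $a$. For $a\in\{s,t,w\}$ all these operators commute. Hence
\begin{align*}
f(\ad_s,\ad_t)&=(L_s^p-R_s^p)(L_t-R_t)-(L_s-R_s)(L_t^p-R_t^p)\\
&=f(L_s,L_t)+f(R_s,R_t)-L_s^pR_t-L_tR_s^p+L_sR_t^p+L_t^pR_s .
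\end{align*}
The first two summands take values in $J$, by Proposition~\ref{invisible}.(ii). Each of the other four multiplies by a power of $s$ or $t$ on \emph{both} sides. Applied to $wz$ or to $zw$, it produces a factor $sw$ or $tw$, and so an element of $J$.
\end{proof}

For later use, we note the terms in which $z$ stands at the right end:
\begin{equation}\label{leading}
\lambda(z)=tww'w\cdot z+\dots,\qquad\mu(z)=f(s,t)w\cdot z+\dots
\end{equation}
All omitted terms have the form $azb$ with $b$ of positive degree. If $\ell$ is $\lambda$ or $\mu$, and $z_1,\dots,z_m\in\Lambda_1$, we put
\begin{equation}\label{longer}
\ell_m(z_1,\dots,z_m)=[\dots[[\ell(z_1),z_2],z_3],\dots,z_m].
\end{equation}
Since $J_k$ is an ideal, $\lambda_m$ is a Lie element of degree $m+7$ in $J_k$, and $\mu_m$ is a Lie element of degree $m+p+3$ in $J$.

\subsection{End of the proof}\label{endsix}
Let $G=G_6$. We denote the classes of the six generators in $\Lambda_1$ by the same letters; then $s,t,x_1,x_2,y$ are admissible. Let $R$ be the $\Fp$-algebra of the monoid which has the same generators and commutation relations as $G$. Sending each generator $g$ to $1+g$ in the completion of $R$ defines a homomorphism on $G$, and hence a graded algebra homomorphism $\Lambda\to R$ that preserves the six letters.

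The letter $z$ commutes with no other letter. By \eqref{leading}, the monomials ending in $z^m$ in the images of $\lambda_m(z,\dots,z)$ and $\mu_m(z,\dots,z)$ add up to
\[ t(x_1x_2-x_2x_1)(sy-ys)(x_1x_2-x_2x_1)z^m\quad\text{and}\quad(s^pt-st^p)(x_1x_2-x_2x_1)z^m, \]
respectively. The first expression consists of eight distinct monomials, since $y$ commutes with none of $s,x_1,x_2$, and $x_1$ does not commute with $x_2$. The second consists of four distinct monomials. So both Lie elements are non-zero for all $m\geq1$, and Theorem~\ref{sixthm} follows from Proposition~\ref{criterion}.(i).\qed

\section{The case $F=K(X,Y)$}\label{secrat}

We now find the same elements in the Galois groups of familiar fields. Recall that global fields, finitely generated transcendental extensions of arbitrary fields, and finite extensions of Hilbertian fields are Hilbertian \cite[Ch.~12, 13]{FJ}.

\begin{theorem}\label{ratthm}
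Let $K$ be a Hilbertian field containing a primitive $p^2$-th root of unity, for example $\mathbb{C}(Z)$ or $\mathbb{Q}(\zeta_{p^2})$. Let $F=K(X,Y)$ and $G=G_F(p)$.
\begin{itemize}
\item[(a)] If $n\geq9$, then $G_{\langle n\rangle,k}\neq G_{(n)}$ for every field $k$ of characteristic $p$.
\item[(b)] If $n\geq p+5$, then $G_{\langle n\rangle}\neq G_{(n)}$.
\item[(c)] For all $j\geq1$ and all $k$, we have $G_{\langle9j\rangle,k}\not\subseteq G_{(8j+1)}$.
\end{itemize}
\end{theorem}

By (a) and (c), the conjecture cannot be repaired by enlarging the field of coefficients, nor by increasing the size of the matrices by a constant.

\subsection{Block triangular representations}
For a tensor $P=\sum a_0\otimes\dots\otimes a_m\in\Lambda^{\otimes(m+1)}$ we write
\[ P\langle z_1,\dots,z_m\rangle=\sum a_0z_1a_1\cdots z_ma_m . \]
The only property of Hilbertian fields that we need is Ikeda's theorem \cite[Proposition~16.4.5]{FJ}. It states that if $\Gamma$ is a finite group and $H$ is a finite $\Gamma$-module, then every epimorphism from the absolute Galois group onto $\Gamma$ lifts to an epimorphism onto $H\rtimes\Gamma$.

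\begin{proposition}\label{hilbert}
Let $F$ be Hilbertian, $\Lambda=\Lambda(F)$ and $m\geq1$. Suppose we are given a tensor $P_\pi\in\Lambda^{\otimes(m+1)}$ for every permutation $\pi$ of $\{1,\dots,m\}$, and that $P_{\id}\neq0$. Then there are $z_1,\dots,z_m\in\Lambda_1$ such that
\[ \sum_\pi P_\pi\langle z_{\pi(1)},\dots,z_{\pi(m)}\rangle\neq0 . \]
\end{proposition}
\begin{proof}
Choose a finite quotient $A$ of $G=G_F(p)$ such that $P_{\id}$ has non-zero image in $\Lambda(A)^{\otimes(m+1)}$. Choose linear forms $\phi_0,\dots,\phi_m$ on $\Lambda(A)$, with $\phi_i$ supported in a single degree $d_i$, such that
\[ (\phi_0\otimes\dots\otimes\phi_m)(P_{\id})\neq0 . \]
Let $M_i=\Fp[A]/I_A^{d_i+1}$, with generator $e_i$, and let $M=M_0\oplus\dots\oplus M_m$. Put $\Gamma_0=A$ and
\[ \Gamma_j=\Hom_{\Fp}(M_j,M_0\oplus\dots\oplus M_{j-1})\rtimes\Gamma_{j-1}\qquad(1\leq j\leq m), \]
where $\Gamma_{j-1}$ acts on $M_j$ through $A$. Thus $\Gamma_m$ is a $p$-group acting on $M$ by block upper triangular matrices, with diagonal blocks given by the action of $A$. Applying Ikeda's theorem $m$ times, we lift $G\to A$ to an epimorphism $G\to\Gamma_m$.

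Put $c_m=0$ and $c_{i-1}=c_i+d_i+1$. Filter $M$ by
\[ M^{r}=\bigoplus_iI_A^{\,r-c_i}M_i , \]
where non-positive powers of $I_A$ mean $\Fp[A]$. Then $\gr M_i$ lives in degrees $c_i,\dots,c_i+d_i$. For $i<j$, all of these degrees exceed those of $\gr M_j$, so every linear map $M_j\to M_i$ raises the filtration. It follows that $IM^r\subseteq M^{r+1}$, and $\gr M$ is a graded $\Lambda$-module. The action of $\Lambda$ is block upper triangular, and on the diagonal blocks it is the natural action through $\Lambda(A)$.

For $1\leq i\leq m$, regard $\phi_i$ as a form on $I_A^{d_i}M_i=\Lambda_{d_i}(A)$ and extend it to a form $\tilde\phi_i$ on $M_i$. Let $Y_i:M_i\to M_{i-1}$ be the map $v\mapsto\tilde\phi_i(v)e_{i-1}$. Choose $g_i\in G$ acting on $M$ as $1+Y_i$, and put $z_i=\bar g_i\in\Lambda_1$. Then $z_i$ kills $\gr M_j$ for $j\neq i$, and
\[ z_i(ae_i)=\phi_i(a)\,e_{i-1}\qquad\text{for all }a\in\Lambda(A). \]

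Now apply a product $a_0z_{\pi(1)}a_1\cdots z_{\pi(m)}a_m$ to $e_m\in\gr M$. No factor raises the block index, and $z_i$ only sees block $i$. So the result is zero unless $\pi=\id$, and in that case it equals $\phi_1(a_1)\cdots\phi_m(a_m)\,a_0e_0$. Hence the sum in the statement sends $e_m$ to an element of $\gr M_0$ on which $\phi_0$ takes the non-zero value $(\phi_0\otimes\dots\otimes\phi_m)(P_{\id})$.
\end{proof}

\subsection{Adjoining a variable}
Commuting elements are supplied by inertia groups.

\begin{proposition}\label{variable}
Let $K$ be a field containing a primitive $p^2$-th root of unity. There are homomorphisms of graded algebras
\[ \Lambda(K)\xrightarrow{\ \iota\ }\Lambda(K(X))\xrightarrow{\ \varepsilon\ }\Lambda(K)\otimes\Fp[T]/(T^{p^2}) \]
and an element $t\in\Lambda_1(K(X))$ such that $\varepsilon\iota(a)=a\otimes1$ for all $a$, $\varepsilon(t)=1\otimes T$, and $t$ commutes with $\iota(\Lambda_1(K))$.
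\end{proposition}
\begin{proof}
The maximal $p$-extension of $K((X))$ is generated by that of $K$ and a compatible system of roots $X^{1/p^j}$. Its Galois group is $D=\Z_p\rtimes G_K(p)$. Here $G_K(p)$ fixes the chosen roots, and it acts on a generator $\tau$ of the inertia group $\Z_p$ through the cyclotomic character, which is $1$ modulo $p^2$.

The inclusion $K(X)\subset K((X))$ gives the first map in
\[ D\longrightarrow G_{K(X)}(p)\longrightarrow G_K(p)\times\Z/p^2 . \]
The second is given by the action on the constants and on $X^{1/p^2}$. The composite is the natural projection. Now apply $\Lambda$, and let $t$ be the image of $\bar\tau$. The last assertion follows from \eqref{tame}.
\end{proof}

\subsection{Proof of Theorem~\ref{ratthm}}
We suppress the maps $\iota$ from the notation. By Proposition~\ref{hilbert}, with $P_{\id}=1\otimes1\otimes1$, there are $x_1,x_2\in\Lambda_1(K)$ with $w=[x_1,x_2]\neq0$.

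Let $E=K(X)$. Proposition~\ref{variable} gives $s\in\Lambda_1(E)$ which commutes with $x_1,x_2$ and satisfies $sw\neq0$. The tensor $ws\otimes w-w\otimes sw$ is non-zero, since its two terms are non-zero and have different bidegrees. As $E$ is Hilbertian, Proposition~\ref{hilbert} gives $y\in\Lambda_1(E)$ with
\[ ww'w=(ws)yw-wy(sw)\neq0 . \]

Finally, apply Proposition~\ref{variable} to $F=E(Y)$. We obtain $t\in\Lambda_1(F)$ such that $s,t,x_1,x_2,y$ are admissible, and
\[ \varepsilon(tww'w)=ww'w\otimes T\neq0,\qquad\varepsilon(f(s,t)w)=s^pw\otimes T-sw\otimes T^p\neq0 . \]

Let $\ell$ be $\lambda$ or $\mu$, and accordingly let $u$ be $tww'w$ or $f(s,t)w$. Expanding \eqref{longer} gives a sum as in Proposition~\ref{hilbert}. By \eqref{leading}, the tensor $P_{\id}$ has the multihomogeneous component $u\otimes1\otimes\dots\otimes1\neq0$. So $\ell_m(z_1,\dots,z_m)\neq0$ for suitable $z_i$. Parts (a) and (b) now follow from Proposition~\ref{criterion}.(i).

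For (c), expand $[\dots[\lambda(z_1),\lambda(z_2)],\dots,\lambda(z_j)]$. Here $P_{\id}$ comes from the product $\lambda(z_1)\cdots\lambda(z_j)$. Its component of multidegree $(7,\dots,7,0)$ is $u\otimes\dots\otimes u\otimes1$ with $u=tww'w$. So the bracket is non-zero for suitable $z_i$.

Choose $g_i\in G_{(8)}$ with $\bar g_i=\lambda(z_i)$, and let $g$ be the iterated commutator of $g_1,\dots,g_j$. Then $g\notin G_{(8j+1)}$. For any $\rho:G\to U_{9j}(k)$, the matrices $\rho(g_i)-1$ vanish below the ninth diagonal, by Proposition~\ref{liein}. Hence $\rho(g)-1$ vanishes below the $9j$-th diagonal, which means that $\rho(g)=1$.\qed

\section{Global and local fields}

Our main result is the following.

\begin{theorem}\label{mainthm}
Let $F$ be a field of characteristic different from $p$, and let $G=G_F(p)$.
\begin{itemize}
\item[(a)] Suppose that $F$ is a number field, or a finite extension of $F_0(X)$, where the field $F_0$ is finite or carries a discrete valuation. Then $G_{\langle n\rangle}\neq G_{(n)}$ for all $n\geq p^3+p^2+p+4$.
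\item[(b)] Suppose that $F$ is a non-archimedean local field containing a primitive $p$-th root of unity. Then $G_{\langle n\rangle}=G_{(n)}$ for all $n$.
\end{itemize}
\end{theorem}

Here discrete valuations have value group $\Z$. Part (a) covers all infinite finitely generated fields, and all function fields in at least two variables over any field, of characteristic different from $p$.

\subsection{A Lie polynomial in two commuting elements}
For part (a) we will make do with a single commuting pair. Let $G$ be any pro-$p$ group, and let $s,t\in\Lambda_1$ commute. The substitution $S\mapsto s$, $T\mapsto t$ maps
\[ \Fp[S,T]^{\otimes3}=\Fp[S_0,T_0,S_1,T_1,S_2,T_2] \]
to $\Lambda^{\otimes3}$, so $P\langle z_1,z_2\rangle$ is defined for every polynomial $P$ in these six variables.

Let $\Phi$ be the Moore determinant in four variables. That is, $\Phi$ is the product of all non-zero linear forms over $\Fp$ in four variables, taken up to scalars. Its degree is
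\[ N=p^3+p^2+p+1 . \]
Write $\Phi=\sum\gamma_{abcd}\,\xi_1^a\xi_2^b\xi_3^c\xi_4^d$, and for $z_1,z_2\in\Lambda$ define
\[ \nu(z_1,z_2)=\sum\gamma_{abcd}\,\bigl[\ad_s^a\ad_t^b(z_1),\ \ad_s^c\ad_t^d(z_2)\bigr]. \]
If $z_1,z_2\in\Lambda_1$, this is a Lie element of degree $N+2$. Expanding the brackets, we get
\begin{equation}\label{nuexp}
\nu(z_1,z_2)=P\langle z_1,z_2\rangle-P'\langle z_2,z_1\rangle,
\end{equation}
where
\begin{align*}
P&=\Phi(S_0-S_1,\ T_0-T_1,\ S_1-S_2,\ T_1-T_2),\\
P'&=\Phi(S_1-S_2,\ T_1-T_2,\ S_0-S_1,\ T_0-T_1).
\end{align*}
Setting $S_1=T_1=0$ shows that $P$ is a non-zero polynomial.

\begin{proposition}\label{nuin}
We have $\nu(z_1,z_2)\in J$ for all $z_1,z_2\in\Lambda$.
\end{proposition}
\begin{proof}
By Proposition~\ref{invisible}.(ii) and \eqref{nuexp}, it suffices to show that $P$ and $P'$ lie in the ideal
\[ \mathfrak a=\bigl(f(S_0,T_0),\,f(S_1,T_1),\,f(S_2,T_2)\bigr). \]
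The ring $\Fp[S,T]/(f)$ is reduced, and so is its third tensor power, as $\Fp$ is perfect. Thus $\mathfrak a$ is a radical ideal, and we only need to check that $P$ and $P'$ vanish at its zeros over $\overline{\mathbb{F}}_p$.

At such a zero, each pair $(S_i,T_i)$ is a multiple $c_i(\alpha_i,\beta_i)$ of a vector with coordinates in $\Fp$. So the four arguments of $\Phi$ lie in the $\Fp$-span of the three elements $c_0,c_1,c_2$. They are therefore linearly dependent over $\Fp$, and one of the factors of $\Phi$ vanishes.
\end{proof}

\begin{remark}
This gives a counterexample with three generators, namely $G=\Z_p^2\amalg\Z_p$. Call the generators $s,t,z$. Since $P'=\pm P$, we have
\[ \nu([s,z],z)=\bigl(((S_0-S_1)\mp(S_1-S_2))P\bigr)\langle z,z\rangle . \]
This is non-zero in the monoid algebra defined as in \S\ref{endsix}. Hence $G_{\langle N+4\rangle}\neq G_{(N+4)}$.
\end{remark}

\subsection{Commuting elements from a valuation}
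Put $q=p^4$, so that $q>N$.

\begin{proposition}\label{valuation}
Let $F$ be a field with a discrete valuation $v$. Suppose that the residue field $\kappa$ contains a primitive $q$-th root of unity, and that $\kappa^\times\neq\kappa^{\times p}$. Then there are commuting elements $s,t\in\Lambda_1(F)$ such that $\Fp[S,T]\to\Lambda(F)$ is injective in degrees less than $q$.
\end{proposition}
\begin{proof}
The characteristic of $\kappa$ is not $p$. By Hensel's lemma, the completion $F_v$ contains a primitive $q$-th root of unity $\zeta$, and its principal units are $q$-th powers. The inertia subgroup of $D=G_{F_v}(p)$ is generated by one element $\tau$, on which $D$ acts through the cyclotomic character.

Let $\psi_1,\psi_2:D\to\Z/q$ be the Kummer characters of a unit whose residue is not a $p$-th power, and of a uniformiser. Then $\psi_1$ is onto, $\psi_1(\tau)=0$, and $\psi_2(\tau)$ generates $\Z/q$. Choose $\sigma\in D$ with $\psi_1(\sigma)=1$. The images of $\sigma$ and $\tau$ under $(\psi_1,\psi_2)$ form a basis of $(\Z/q)^2$. Let $s,t\in\Lambda_1(F)$ be the images of $\bar\sigma,\bar\tau$. They commute by \eqref{tame}.

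We claim that the restriction $H^1(F,\Z/q)\to H^1(F_v,\Z/q)$ is onto. The valuation $v$ splits completely in $F'=F(\zeta)$. By Kummer theory and weak approximation, there is a class in $H^1(F',\Z/q)$ with prescribed restriction at one place above $v$ and trivial restriction at the others. By the double coset formula, its corestriction to $F$ has the prescribed restriction to $F_v$.

So $(\psi_1,\psi_2)$ comes from a homomorphism $G_F(p)\to(\Z/q)^2$. This induces a map
\[ \Lambda(F)\longrightarrow\Lambda((\Z/q)^2)=\Fp[S,T]/(S^q,T^q) \]
sending $s,t$ to $S,T$, which proves the proposition.
\end{proof}

\subsection{Demushkin groups}
Recall that a pro-$p$ group $G$ is a Demushkin group of rank $d$ if $H^1(G,\Fp)$ has finite dimension $d$, $H^2(G,\Fp)\cong\Fp$, and the cup product is a non-degenerate pairing on $H^1(G,\Fp)$.

\begin{theorem}\label{demushkin}
If $G$ is a Demushkin group of rank $d\geq3$, then $J=0$. Hence $G_{\langle n\rangle}=G_{(n)}$ for all $n$.
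\end{theorem}

Put $V=\Lambda_1$, so that $V^*=H^1(G,\Fp)$. Define $r\in V\otimes V$ by $(\chi\otimes\psi)(r)=\chi\cup\psi$. Let $\mathcal T$ be the tensor algebra of $V$, and let $R=\mathcal T/(r)$. A \emph{chain} is a sequence $\chi_1,\dots,\chi_n$ of non-zero elements of $V^*$ with $\chi_i\cup\chi_{i+1}=0$ for all $i$. We will show that all chains come from representations, and that they separate the elements of $R$. The first fact is known (see \cite{MT17c}); we include a short proof.

\begin{proposition}\label{realise}
Every chain $\chi_1,\dots,\chi_n$ is the sequence of characters of a representation $G\to U_{n+1}(\Fp)$.
\end{proposition}
\begin{proof}
This is clear for $n=1$. Let $n\geq2$, and let $M=\Fp^n$ be a representation with characters $\chi_1,\dots,\chi_{n-1}$. Write $M_j$ for the span of the first $j$ basis vectors. To add a column, we must lift $\chi_n\in H^1(G,M/M_{n-1})$ to $H^1(G,M)$. The obstruction lies in $H^2(G,M_{n-1})$, and its image in $H^2(G,M_{n-1}/M_{n-2})$ is $\pm\chi_{n-1}\cup\chi_n=0$. So it suffices to show that
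\[ H^2(G,M_{n-1}/M_{j-1})\longrightarrow H^2(G,M_{n-1}/M_j) \]
is injective for $1\leq j\leq n-2$.

The kernel is the image of $H^2(G,M_j/M_{j-1})$. This group already maps to zero in $H^2(G,M_{j+1}/M_{j-1})$. Indeed, the connecting map
\[ H^1(G,M_{j+1}/M_j)\longrightarrow H^2(G,M_j/M_{j-1}) \]
is the cup product with $\pm\chi_j$, which is onto.
\end{proof}

For $\psi\in V^*$, let $\partial_\psi:\mathcal T_n\to\mathcal T_{n-1}$ be the contraction of the last factor with $\psi$, and put $v_\psi=\partial_\psi r\in V$. Then $\chi(v_\psi)=\chi\cup\psi$, so $\psi\mapsto v_\psi$ is an isomorphism.

\begin{proposition}\label{independent}
Let $v,v'\in V$ be linearly independent, and let $b,b'\in R_j$. If $bv+b'v'=0$, then $b=b'=0$.
\end{proposition}
\begin{proof}
We use induction on $j$, the case $j=0$ being clear. Lift $b$ and $b'$ to $\mathcal T$. Then $bv+b'v'\in cr+(r)V$ for some $c\in\mathcal T_{j-1}$. Applying $\partial_\psi$, we get
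\[ \psi(v)\,b+\psi(v')\,b'=cv_\psi\quad\text{in $R$, for all }\psi\in V^*. \]
Since $d\geq3$, some $\psi\neq0$ kills both $v$ and $v'$. For this $\psi$ we have $cv_\psi=0$, so $c=0$ in $R$ by the induction hypothesis. Letting $\psi$ vary, we conclude that $b=b'=0$.
\end{proof}

\begin{proposition}\label{separate}
Let $W\subseteq V^*$ be a subspace with annihilator $W^\perp\subseteq V$, and let $n\geq1$. Suppose that $a\in\mathcal T_n$ is killed by $\chi_1\otimes\dots\otimes\chi_n$ for every chain with $\chi_n\in W$. Then $a\in(r)+\mathcal T_{n-1}W^\perp$.
\end{proposition}
\begin{proof}
This is clear if $n=1$ or $W=0$. Otherwise we use induction on $n$. Let $0\neq\psi\in W$. Then $\partial_\psi a$ is killed by all chains of length $n-1$ whose last member vanishes on $v_\psi$. By the induction hypothesis,
\[ \partial_\psi a=b_\psi v_\psi\quad\text{in }R \]
for some $b_\psi\in R_{n-2}$. This element is unique by Proposition~\ref{independent}, so it does not change when $\psi$ is rescaled. If $\psi,\psi'\in W$ are linearly independent, then
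\[ (b_{\psi+\psi'}-b_\psi)v_\psi+(b_{\psi+\psi'}-b_{\psi'})v_{\psi'}=0, \]
and Proposition~\ref{independent} gives $b_\psi=b_{\psi'}$. Thus $b_\psi$ does not depend on $\psi$.

Let $b\in\mathcal T_{n-2}$ be a lift of the common value, and put $a'=a-br$. Then $\partial_\psi a'\in(r)$ for all $\psi\in W$. Extend a basis of $W$ to a basis $(\psi_j)$ of $V^*$, with dual basis $(e_j)$. In the sum $a'=\sum_j(\partial_{\psi_j}a')e_j$, the terms with $\psi_j\in W$ lie in $(r)$, and the others lie in $\mathcal T_{n-1}W^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{demushkin}]
The natural map $\mathcal T\to\Lambda$ is onto, because $G$ is finitely generated. We check that it kills $r$. Take a linear form $\phi$ on $\Lambda_2$, and extend it to $\Fp[[G]]/I^3$ with $\phi(1)=0$. Let $\sum\chi_i\otimes\psi_i$ be its pullback to $V\otimes V$. Then
\[ \sum\chi_i(g)\psi_i(h)=\phi((g-1)(h-1))=\phi(gh)-\phi(g)-\phi(h) \]
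is a coboundary. So $\sum\chi_i\cup\psi_i=0$, which says that $\phi$ kills the image of $r$. As $\phi$ was arbitrary, this image is zero.

Now let $a\in\mathcal T_n$ map into $J$, where $n\geq1$. By Proposition~\ref{realise} and \eqref{entry}, $a$ is killed by every chain of length $n$. Proposition~\ref{separate} with $W=V^*$ gives $a\in(r)$, so $a$ maps to zero. Since also $1\notin J$, we get $J=0$. The last assertion follows from Proposition~\ref{criterion}.(ii).
\end{proof}

\subsection{Proof of the main theorem}
Ad (a): The field $F$ is Hilbertian. We first find a valuation as in Proposition~\ref{valuation}. If $F$ is a number field, take a place above a prime number which is $1$ modulo $q$. Otherwise, take the valuation of $F_0(X)$ defined by the minimal polynomial over $F_0$ of a primitive $q$-th root of unity, and extend it to $F$. In both cases $\kappa$ contains a primitive $q$-th root of unity. If $\kappa$ is finite, then $p$ divides $|\kappa^\times|$, so $\kappa^\times\neq\kappa^{\times p}$. If $\kappa$ is infinite, then the discrete valuation of $F_0$ extends to the finite extension $\kappa$, and a uniformiser is not a $p$-th power.

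Let $s,t\in\Lambda_1(F)$ be given by Proposition~\ref{valuation}. For $m\geq2$ and $z_i\in\Lambda_1(F)$, consider
\[ [\dots[\nu(z_1,z_2),z_3],\dots,z_m]. \]
This is a Lie element of degree $N+m$, and it lies in $J$ by Proposition~\ref{nuin}. By \eqref{nuexp}, its tensor $P_{\id}$ is the image of $P\otimes1\otimes\dots\otimes1$. This image is non-zero, because $P$ is a non-zero polynomial of degree $N<q$. By Proposition~\ref{hilbert}, the Lie element is non-zero for suitable $z_i$. Proposition~\ref{criterion}.(i) now gives $G_{\langle n\rangle}\neq G_{(n)}$ for all $n\geq N+3$.

Ad (b): We use the structure of $G_F(p)$ for local fields \cite[\S VII.5]{NSW}. If the residue characteristic is $p$, then $G$ is a Demushkin group of rank $[F:\mathbb{Q}_p]+2$, and Theorem~\ref{demushkin} applies. Otherwise
\[ G=\langle\sigma,\tau\mid\sigma\tau\sigma^{-1}=\tau^\theta\rangle=\Z_p\rtimes\Z_p, \]
where $\theta\equiv1\pmod p$ is the order of the residue field. This case is due to Min\'a\v{c} and T\^an \cite{MT15}, and we give a proof for completeness.

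Let $p^j$ be the least power of $p$ with $p^j\geq n$, and let $g=\tau^a\sigma^b\in G_{\langle n\rangle}$. Sending $\tau$ to $1$ and $\sigma$ to a Jordan block of size $n$ shows that $p^j$ divides $b$. Next, let $G$ act on $\Fp[X]/(X^n)$, where $\tau$ is multiplication by $1+X$, and $\sigma$ is the ring automorphism with $1+X\mapsto(1+X)^\theta$. This representation is unitriangular, and $g\cdot1=(1+X)^a$. So $p^j$ divides $a$ as well. Therefore $g\in G_{(p^j)}\subseteq G_{(n)}$.\qed

\end{document}
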